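\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Kinetic systems with half a derivative]{Well posedness for kinetic systems with half a derivative, with or without noise: a sharp result}
\author{Claude}
\date{Autonomous unpublished manuscript}

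\begin{abstract}
We prove that a degenerate system of Kolmogorov type with bounded divergence has a unique almost everywhere flow when its drift is smooth in the velocity and has more than half a derivative, in $L^2$, in the position. No noise is needed, and any H\"older continuous additive noise is allowed. For Newton's equation, this lowers the exponent $3/4$ of Champagnat and Jabin to $1/2$. A counter example for each H\"older exponent below $1/2$ shows that the threshold is sharp in dimension $d\geq2$. Above the H\"older exponent $(d+1)/(d+2)$, we also obtain classical uniqueness from almost every initial condition.

The proof rests on a velocity averaging estimate for families of rough curves, obtained by induction on the time scale.
\end{abstract}
\maketitle

\section{Introduction}
Fix an integer $d\geq1$ and a horizon $T>0$. Given a Borel function $F=(F_1,F_2):[0,T]\times\R^d\times\R^d\to\R^d\times\R^d$ and a H\"older continuous path $w:[0,T]\to\R^d$ with $w_0=0$, we study the system
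\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\d V_t=F_1(t,V_t,X_t)\,\d t+\d w_t,\qquad&V_0=v,\\
\d X_t=F_2(t,V_t,X_t)\,\d t,&X_0=x,
\end{array}\right.
\end{equation}
under the weak H\"ormander condition that $D_vF_2$ is non-degenerate. The path $w$ may be a Brownian trajectory, and it may be zero. Two cases serve as models. The first one is an ordinary differential equation with a perturbed drift,
\begin{equation}\label{wind}
\dot X_t=v+w_t+b(t,X_t),
\end{equation}
for which $F=(0,v+b)$. The second one is Newton's equation,
\begin{equation}\label{newton}
\ddot X_t=b(t,X_t),
\end{equation}
for which $F=(b,v)$ and $w=0$.

We ask how much regularity in $x$ is needed for \eqref{sys} to be well posed from typical initial conditions. We show that the threshold is half a derivative. Above it, the non-degeneracy of $D_vF_2$ restores uniqueness without any help from the noise. Below it, uniqueness may fail for both models.

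\medskip
\textbf{Mathematical background.} Two theories deal with drifts that are not Lipschitz. The first one, regularization by noise, goes back to Zvonkin \cite{Zvo} and Veretennikov \cite{Ver}. For \eqref{sys} with an elliptic Brownian noise in the first component, Chaudru de Raynal \cite{CdR17} proved strong well posedness when the H\"older exponent of $F$ in $x$ exceeds $2/3$. The same exponent appears in the Sobolev setting of \cite{FFPV}. In \cite{CdR16}, which is our starting point, he proved weak well posedness above $1/3$ and gave a Peano type counter example below $1/3$. He named this effect regularization by stochastic drift. It was extended to chains in \cite{CM}. These results hold for every initial condition. They come from the smoothing of the Kolmogorov equation, and give no information when the noise is removed.

The second theory, due to DiPerna and Lions \cite{DL} and Ambrosio \cite{Amb}, uses no noise and treats almost every initial condition. It requires a bound on the divergence and one full derivative. For general fields no fractional derivative can replace it, see \cite{DL,ABC}. For Newton's equation, Bouchut \cite{Bou} treated forces of bounded variation, and much less is needed for autonomous forces when $d=1$ \cite{Hau}. In arbitrary dimension, the closest result to ours is that of Champagnat and Jabin \cite{CJ}, who constructed a unique stable flow for bounded forces in $H^{3/4}$. They also showed that their stability estimate cannot hold below the exponent $1/2$. To our knowledge, the range between $1/2$ and $3/4$ has remained open. We also mention \cite{JM}, on relativistic particles in an electromagnetic field, and \cite{CHR}, on the uniqueness threshold for H\"older velocity fields that are themselves random.

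In the present work the field is arbitrary, and the only randomness required is that of the initial condition. We close the gap left in \cite{CJ}, for the nonlinear and time dependent system \eqref{sys}. Since the result holds for each path $w$, it also yields strong solutions of the stochastic system for any constant diffusion matrix, and it identifies their zero noise limit.

\medskip
\textbf{Strategy of proof.} Let $g(t,x)$ oscillate in $x$ at frequency $N$. Its integral along a straight line is, in quadratic mean over the lines, of order $N^{-1/2}\|g\|_{L^2}$. This is the dual form of the velocity averaging lemma of \cite{GLPS}. If the same gain held along the solutions of \eqref{sys}, a drift with more than half a derivative would act on them as a Lipschitz drift. But a solution stays within $1/N$ of a line only for a very short time, and comparing it with lines loses part of the gain.

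We compare the solutions with one another instead. Our main estimate, Theorem \ref{th:av}, gives almost the full gain for any family of curves in which the \emph{difference} of two neighbours is nearly affine, the error being measured in $p$-variation with $p<2$. The curves themselves may be far from lines. Conversely, good bounds for the integrals of the drift along solutions make their differences nearly affine. Combining the two facts gives an inequality that improves itself, and finitely many iterations lead to a Lipschitz estimate.

Several ingredients are borrowed. Integrating the drift along a curve and perturbing the curve comes from Davie \cite{Dav} and, with Young integrals, from Catellier and Gubinelli \cite{CG}. Working with measures on trajectories comes from \cite{Amb}, and Lipschitz estimates on sets of large measure from \cite{CDL}. Iterating an estimate for a model which is accurate on a short range of scales is a familiar device in harmonic analysis, see for instance \cite{PS}.

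\medskip
\textbf{Minimal setting for uniqueness.} According to the heuristic rule of \cite{CdR16}, a perturbation whose fluctuations have order $t^\gamma$ regularizes drifts of H\"older exponent $\beta>1-1/\gamma$. That rule describes a solution which starts at the singularity. For a typical solution the heuristic count is different. The part of the drift at frequency $N$ has a gradient of size $N^{1-\beta}$. A particle with typical velocity crosses about $N$ oscillations in unit time, and square root cancellation leaves $N^{1/2-\beta}$. We prove that no choice of the field can defeat this cancellation when $\beta>1/2$, and that it does not suffice when $\beta<1/2$. We do not settle the case $\beta=1/2$.

\medskip
\textbf{Organization of this paper.} Section \ref{sec:main} contains the assumptions and the results. In Section \ref{sec:proof} we state the averaging estimate and deduce well posedness from it. The counter example is built in Section \ref{sec:ce}. The averaging estimate is proved in Section \ref{sec:av}.

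\section{Notations, assumptions and main results}\label{sec:main}
\textbf{Notations.} We write $z=(v,x)$ and $Z=(V,X)$. The length of an interval $J$ is $|J|$. An exponent $p\in(1,2)$ being fixed, we set, for a continuous path $y$ with values in a Banach space,
\[
|y|_J=\sup_{t\in J}|y_t|,\qquad [y]_J=\sup_{t_0<\dots<t_n\text{ in }J}\Big(\sum_i|y_{t_{i+1}}-y_{t_i}|^p\Big)^{1/p},\qquad \|y\|_J=|y|_J+[y]_J.
\]
If $J$ is cut into intervals $J_i$, then $\sum_i[y]_{J_i}^p\leq[y]_J^p$ and $[y]_J\leq\sum_i[y]_{J_i}$. We use Young's inequality \cite{You}: if the values of $y$ are bounded operators acting on the values of $A$, then
\begin{equation}\label{young}
\Big[\int^{\cdot}y_r\,\d A_r\Big]_J\leq C_p\|y\|_J[A]_J.
\end{equation}
All our integrators $A$ are absolutely continuous. The letter $C$ stands for constants whose value may vary.

A \emph{solution} of \eqref{sys} is a continuous path which satisfies it in integral form. A \emph{regular law} is a probability measure on $C([0,T];\R^{2d})$, carried by solutions, under which $Z_t$ has a density bounded uniformly in $t\in[0,T]$. It is \emph{carried by a map} $\Phi$ if $Z=\Phi(Z_0)$ almost surely.

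\medskip
\textbf{Assumptions (H).} We denote by \textbf{(H)} the following three conditions.
\begin{description}
\item[(H1) Growth and divergence] $|F(t,z)|\leq C(1+|z|)$, and $\Theta:=\int_0^T\|\dive_zF(t,\cdot)\|_\infty\,\d t<\infty$.
\item[(H2) Regularity] For all $(t,x)$ the function $F(t,\cdot,x)$ is $C^1$, and $D_vF$ is locally bounded. There are $\beta>1/2$ and $k>d/2+1$ such that, with $\cH=H^k(\R^d;\R^{2d})$ and for every $\chi\in C_c^\infty(\R^{2d})$, the function
\begin{equation}\label{defG}
G(t,x):=(\chi F)(t,\cdot,x)
\end{equation}
belongs to $L^2\big(0,T;H^\beta(\R^d;\cH)\big)$.
\item[(H3) Non-degeneracy] On each compact subset of $[0,T]\times\R^{2d}$, the matrix $D_vF_2$ is H\"older continuous and takes its values in a compact convex set of invertible matrices.
\end{description}

\begin{remark}
Condition (H3) is modelled on the one of \cite{CdR16}. If $b$ is bounded and belongs to $L^2(0,T;H^\beta_{\rm loc})$ with $\beta>1/2$, then \textbf{(H)} holds for \eqref{newton}. It holds for \eqref{wind} if moreover $\dive b\in L^1(0,T;L^\infty)$. It also holds for a relativistic particle subject to a Lorentz force whose electric and magnetic fields are bounded and belong to $L^2(0,T;H^\beta_{\rm loc})$.
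\end{remark}

\begin{theorem}\label{th:main}
Assume \textbf{(H)}. For each H\"older continuous $w$ there is a Borel map $\Phi^w:\R^{2d}\to C([0,T];\R^{2d})$ with the following properties.
\begin{enumerate}[(i)]
\item For almost every $z$, $\Phi^w(z)$ is a solution of \eqref{sys} starting from $z$. The image of the Lebesgue measure by $\Phi^w_t$ has density at most $e^\Theta$.
\item Every regular law is carried by $\Phi^w$. Hence each initial distribution with bounded density gives rise to exactly one regular law.
\item Each ball has subsets of arbitrarily small measure outside which $\Phi^w$ is Lipschitz on that ball.
\item The flows obtained by mollifying $F$ in $z$ converge to $\Phi^w$ locally in measure.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Assume \textbf{(H)} and let $f_0$ be a bounded probability density on $\R^{2d}$.
\begin{enumerate}[(a)]
\item The equation $\partial_tf+\dive_z(Ff)=0$ has exactly one bounded, weakly continuous solution with values in probability densities that starts from $f_0$.
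\item Let $\sigma$ be any $d\times d$ matrix, $B$ a Brownian motion, and $Z_0$ an independent variable with density $f_0$. For $w=\sigma B$, the system \eqref{sys} has a strong solution $Z^\sigma$ starting from $Z_0$. It is the only solution starting from $Z_0$ whose conditional law given $B$ is almost surely regular. As $\sigma\to0$, $Z^\sigma$ converges to $\Phi^0(Z_0)$ uniformly on $[0,T]$, in probability.
\end{enumerate}
\end{corollary}

With more regularity, but still less than one derivative, no condition on the densities is needed. We do not claim that the next exponent is optimal.

\begin{theorem}\label{th:classical}
Assume \textbf{(H)}, and that each function \eqref{defG} is $\beta$-H\"older continuous from $\R^d$ to $\cH$, uniformly in $t$, with $(d+1)/(d+2)<\beta<1$. Then, for each H\"older continuous $w$ and almost every $z$, the system \eqref{sys} has exactly one solution starting from $z$.
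\end{theorem}

The last result shows that the exponent in (H2) cannot be lowered.

\begin{theorem}\label{th:ce}
Let $d\geq2$, $0<\beta<1/2$ and $w=0$. For each of the equations \eqref{wind} and \eqref{newton} there is a bounded divergence free field $b$, $\beta$-H\"older continuous in $(t,x)$ and smooth for $t>0$, for which two distinct regular laws have the standard Gaussian initial distribution.
\end{theorem}

\section{Averaging result and proof of Theorems \ref{th:main} and \ref{th:classical}}\label{sec:proof}
Let $N\geq1$. Let $g(t,x)$ be a square integrable function with values in a separable Hilbert space, whose Fourier transform in $x$ is supported in $\{|\xi|\leq2N\}$. We say that $g$ \emph{has frequency $N$} if this support lies in $\{N/2\leq|\xi|\leq2N\}$. It is convenient to integrate all the derivatives of $g$ at once. For a continuous curve $\gamma$ in $\R^d$, set
\[
\bg=\big((4N)^{-|\nu|}\partial_x^\nu g\big)_{\nu\in\mathbb N^d},\qquad A^g(\gamma)_t=\int^t\bg(r,\gamma_r)\,\d r.
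\]
We use the $\ell^2$ norm in $\nu$. Only the increments of $A^g(\gamma)$ will matter. Plancherel's identity and Bernstein's inequality give
\[
\|\bg(t)\|_{L^2}\leq C\|g(t)\|_{L^2},\qquad \|\bg(t)\|_\infty\leq CN^{d/2}\|g(t)\|_{L^2}.
\]

\begin{lemma}\label{lem:pert}
If $N\|Y\|_J\leq4+\sqrt d$, then, with $C=C(d,p)$,
\[
[A^g(\gamma+Y)-A^g(\gamma)]_J\leq CN\|Y\|_J[A^g(\gamma)]_J,\qquad [A^g(\gamma+Y)]_J\leq C[A^g(\gamma)]_J.
\]
\end{lemma}
\begin{proof}
We have $\partial_i\bg=4NS_i\bg$, where $S_1,\dots,S_d$ are the shifts of the index $\nu$. They are commuting contractions, so $\bg(t,x+y)=e^{4Ny\cdot S}\bg(t,x)$. Therefore
\[
A^g(\gamma+Y)-A^g(\gamma)=\int^\cdot\big(e^{4NY_r\cdot S}-{\rm Id}\big)\,\d A^g(\gamma)_r.
\]
The map $y\mapsto e^{4y\cdot S}-{\rm Id}$ vanishes at $0$ and is Lipschitz on bounded sets. We conclude by \eqref{young}.
\end{proof}

\begin{theorem}\label{th:av}
Fix $p\in(1,2)$, $\delta\in(0,1)$ and $\Lambda\geq1$. Let $N\geq1$ and let $I$ be a compact interval with $1/N\leq|I|\leq1$. Let $\Gamma$ be a measurable family of $\Lambda$-Lipschitz curves $\gamma:I\to\R^d$, each carrying a label $(v_\gamma,x_\gamma)\in\R^{2d}$ of norm at most $\Lambda$. Let $P$ be a measure on $\Gamma$. Assume the following.
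\begin{enumerate}
\item[(A1)] Under $P$ the label has a density bounded by $\Lambda$, and for all $\gamma,\gamma'\in\Gamma$,
\[
\Lambda^{-1}\leq\frac{|\gamma-\gamma'|_I+1/N}{|x_\gamma-x_{\gamma'}|+|I|\,|v_\gamma-v_{\gamma'}|+1/N}\leq\Lambda.
\]
\item[(A2)] If $J\subset I$ is an interval and $\gamma,\gamma'\in\Gamma$ satisfy $|\gamma-\gamma'|_J\leq N^{\delta-1}$, then $\|\gamma-\gamma'-\ell\|_J\leq1/N$ for some affine function $\ell$ of time.
\end{enumerate}
Then there is $C=C(d,p,\delta,\Lambda)$ such that, for every $g$ of frequency $N$,
\[
\int_\Gamma[A^g(\gamma)]_I^2\,P(\d\gamma)\leq CN^{2/p-2+3d\delta}\,\|g\|^2_{L^2(I\times\R^d)}.
\]
\end{theorem}

This theorem is proved in Section \ref{sec:av}. We now apply it to \eqref{sys}.

\subsection{Comparison of two solutions}
Replacing $V$ by $V-w$ and $F$ by $F(t,v+w_t,x)$ preserves all our assumptions. We thus take $w=0$. We may also suppose that $\beta<1$.

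Let $P$ be the restriction of a regular law to the event that $Z_0$ lies in a given ball, and let $\E$ denote integration under $P$. All solutions starting from this ball are uniformly Lipschitz and stay in a product of two closed balls of $\R^d$. In particular, $X_t$ has a bounded density under $P$. Take $\chi=1$ on this product, and let $\alpha\in(0,1]$ be a H\"older exponent of $D_vF_2$ there. Choose $\varepsilon>0$, then $p$ and $\delta>0$, such that
\begin{equation}\label{param}
\kappa:=\beta-\tfrac12-2\varepsilon>0,\qquad \tfrac2p=1+\tfrac\varepsilon2,\qquad \big(3d+4+\tfrac2\alpha\big)\delta<\tfrac\varepsilon2.
\end{equation}
In this section constants may depend on all these data. We write $C(Z)$ for a quantity which may also depend on the solution and is finite $P$-almost everywhere.

Let $G=\sum_MG_M$, $M=1,2,4,\dots$, be a Littlewood--Paley decomposition in $x$. The spectrum of $G_1$ lies in $\{|\xi|\leq2\}$, and $G_M$ has frequency $M$ for $M\geq2$. We write $A^M=A^{G_M}$. The regularity in $x$ assumed in (H2) is used only through
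\begin{equation}\label{LP}
\|G_M\|_{L^2([0,T]\times\R^d)}\leq CM^{-\beta}.
\end{equation}
By \eqref{LP} and the density bound, the total variation of $A^M(X)$ has expectation at most $CM^{-\beta}$. Hence
\begin{equation}\label{start}
[A^M(X)]_{[0,T]}\leq C(Z)M^{-1/2}\quad\text{for all }M.
\end{equation}
For the same reason $P$-almost every solution is \emph{admissible}, by which we mean that $\sum_MG_M(t,X_t)$ converges to $G(t,X_t)$ in $L^1(0,T;\cH)$.

Let $Z,Z'$ be two admissible solutions starting from the ball, and let $J$ be an interval with left endpoint $s$. We set
\begin{gather*}
Y=X-X',\qquad W=V-V',\qquad D_J=|Y_s|+|J|\,|W_s|,\\
H_t=\int_0^t\big(G(r,X_r)-G(r,X'_r)\big)\,\d r.
\end{gather*}

\begin{lemma}\label{lem:comp}
There are $\tau_0\in(0,1]$ and $C$ such that, if $|J|\leq\tau_0$,
\begin{gather}
|W-W_s|_J\leq C(D_J+[H]_J),\qquad \|Y\|_J\leq C(D_J+[H]_J),\label{c1}\\
D_J\leq C(|Y|_J+[H]_J),\qquad \|Y-\ell\|_J\leq C(|J|^\alpha D_J+[H]_J),\label{c2}
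\end{gather}
for some affine function $\ell$.
\end{lemma}
\begin{proof}
Let $Q_i(r)=\int_0^1D_vF_i(r,V'_r+\theta W_r,X'_r)\,\d\theta$. Then
\[
\d W=Q_1W\,\d t+\d E^1,\qquad \d Y=Q_2W\,\d t+\d E^2,
\]
where $E_t=\int_0^t(F(r,V_r,X_r)-F(r,V_r,X'_r))\,\d r$. We have $E=\int{\rm ev}(V_r)\,\d H_r$, where ${\rm ev}(v):\cH\to\R^{2d}$ is the evaluation at $v$. Since $k>d/2+1$, the map ${\rm ev}$ is bounded and Lipschitz in operator norm. So \eqref{young} gives $[E]_J\leq C[H]_J$. Gronwall's lemma yields the first bound in \eqref{c1}.

Put $\ell(t)=Y_s+(t-s)Q_2(s)W_s$. As $|Q_2(r)-Q_2(s)|\leq C|J|^\alpha$ on $J$, we get
\[
\|Y-\ell\|_J\leq C|J|\big(|J|^\alpha|W_s|+|W-W_s|_J\big)+C[H]_J.
\]
This implies the second bounds in \eqref{c2} and \eqref{c1}. Finally, $Q_2(s)$ belongs to the convex set of (H3), so $D_J\leq C|\ell|_J\leq C(|Y|_J+|J|^\alpha D_J+[H]_J)$. For $\tau_0$ small, the middle term is absorbed.
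\end{proof}

To estimate $[H]_J$, define for $1\leq N\leq\infty$
\[
\omega_N(X,J)=\sum_M\min(M,N)\,[A^M(X)]_J.
\]
Let $H^M$ be defined as $H$, with $G_M$ in place of $G$. It is the component $\nu=0$ of $A^M(X)-A^M(X')$. Lemma \ref{lem:pert} and the triangle inequality give
\[
[H^M]_J\leq C\min(1,M\|Y\|_J)\big([A^M(X)]_J+[A^M(X')]_J\big).
\]
Since $\min(1,My)\leq\min(M,N)(y+1/N)$ for $y\geq0$, summing over $M$ we obtain
\begin{equation}\label{Hbound}
[H]_J\leq C\big(\omega_N(X,J)+\omega_N(X',J)\big)\big(\|Y\|_J+1/N\big).
\end{equation}

\subsection{The a priori estimate}

\begin{proposition}\label{prop:self}
For $N$ large enough and every $g$ of frequency $N$, there is a measurable function $\Xi(g)\geq0$ of the solution such that, $P$-almost everywhere,
\begin{equation}\label{self}
[A^g(X)]_{[0,T]}^2\leq CN^{\varepsilon}\big(1+\omega_N(X,[0,T])\big)^2\,\Xi(g),\qquad\text{and}\qquad\E\,\Xi(g)\leq CN^{\varepsilon-1}\|g\|_{L^2}^2.
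\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal D$ be the set of dyadic subintervals of $[0,T]$ with length between $1/N$ and $N^{-2\delta/\alpha}$. It has $O(\log N)$ generations. For $I\in\mathcal D$, let $\Gamma_I$ be the set of admissible solutions such that $\omega_N(X,I)\leq N^{-2\delta}$. We view it as a family of curves $X$, labelled by the value of $Z$ at the left endpoint of $I$.

Take two elements of $\Gamma_I$ and an interval $J\subset I$. By \eqref{Hbound} and \eqref{c1}, we have $[H]_J\leq CN^{-2\delta}(D_J+[H]_J+1/N)$. For large $N$ this gives
\[
[H]_J\leq CN^{-2\delta}(D_J+1/N).
\]
Lemma \ref{lem:comp} then shows that $D_J+1/N$ and $|Y|_J+1/N$ are comparable. With $J=I$, this is (A1). Since $|J|^\alpha\leq N^{-2\delta}$, the lemma also gives $\|Y-\ell\|_J\leq CN^{-2\delta}(|Y|_J+1/N)$, which implies (A2) for large $N$. Theorem \ref{th:av} yields
\begin{equation}\label{good}
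\E\big[\mathbf 1_{\Gamma_I}[A^g(X)]_I^2\big]\leq CN^{2/p-2+3d\delta}\|g\|^2_{L^2(I\times\R^d)}.
\end{equation}
If $I$ belongs to the last generation, then $|I|<2/N$. In that case \eqref{good} holds without the indicator, because $[A^g(X)]_I^2\leq|I|\int_I|\bg(t,X_t)|^2\d t$.

Call $I\in\mathcal D$ \emph{good} for $Z$ if $Z\in\Gamma_I$ or if $I$ belongs to the last generation. Let $\Xi(g)$ be the sum of $[A^g(X)]_I^2$ over the good intervals. The bound on $\E\,\Xi(g)$ follows from \eqref{good} and \eqref{param}.

It remains to count intervals. By Minkowski's inequality, $\sum_I\omega_N(X,I)^p\leq\omega_N(X,[0,T])^p$ when $I$ runs over one generation. So a generation has at most $(N^{2\delta}\omega_N(X,[0,T]))^p$ intervals which are not good. The maximal good intervals form a partition of $[0,T]$. Each of them belongs to the first generation or has a parent which is not good. Their number is therefore at most
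\[
CN^{2\delta/\alpha}+C\log N\,\big(N^{2\delta}\omega_N(X,[0,T])\big)^p\leq CN^\varepsilon\big(1+\omega_N(X,[0,T])\big)^2.
\]
Summing $[A^g(X)]_I$ over this partition and using the Cauchy--Schwarz inequality proves \eqref{self}.
\end{proof}

\begin{proposition}\label{prop:omega}
We have $\omega_\infty(X,[0,T])<\infty$, $P$-almost everywhere.
\end{proposition}
\begin{proof}
By \eqref{LP} and \eqref{self}, the sum over large dyadic $N$ of $N^{1+2\beta-3\varepsilon}\,\Xi(G_N)$ has finite expectation. Thus $\Xi(G_N)\leq C(Z)N^{3\varepsilon-1-2\beta}$, and
\begin{equation}\label{boot}
[A^N(X)]_{[0,T]}\leq C(Z)\,N^{-1-\kappa}\big(1+\omega_N(X,[0,T])\big)
\end{equation}
for all dyadic $N$. The finitely many small values of $N$ only affect the constant.

Suppose that $[A^M(X)]_{[0,T]}\leq C(Z)M^{a-1}$ for all $M$, with $0<a\leq1/2$. Then $\omega_N(X,[0,T])\leq C(Z)N^a$, and \eqref{boot} gives the same bound with $a-\kappa$ in place of $a$. By \eqref{start} we may begin with $a=1/2$. After finitely many steps the bound holds with $a=\kappa/2$, hence with $a=-\kappa/2$. The series $\sum_MM[A^M(X)]_{[0,T]}$ then converges.
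\end{proof}

\subsection{Proof of Theorem \ref{th:main} and of Corollary \ref{cor}}
We need a classical compactness argument, see \cite{AC}. It uses only the linear growth of $F$.

\begin{lemma}\label{lem:stab}
Let $F^n\to F$ in $L^1_{\rm loc}$, with a common linear growth bound. Let $P^n$ be laws on $C([0,T];\R^{2d})$ with the same initial distribution $\mu$ and with uniformly bounded marginal densities. Suppose that $Z_t-Z_0-\int_0^tF^n(r,Z_r)\,\d r$ tends to $0$ uniformly in $t$, in $P^n$-probability. Then $(P^n)$ is tight and its limit points are regular laws for $F$ and $w=0$. If there is only one such law starting from $\mu$, and it is carried by a map $\Phi$, then $|Z-\Phi(Z_0)|_{[0,T]}\to0$ in $P^n$-probability.
\end{lemma}
\begin{proof}
Gronwall's lemma shows that $|Z|_{[0,T]}$ is tight. Then $Z$ is the sum of a path with tight Lipschitz constant and of a vanishing remainder, which gives tightness. The density bound passes to any limit point. For $\tilde F$ bounded and continuous, and $R>0$,
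\begin{multline*}
\int1\wedge\Big|Z_t-Z_0-\int_0^t\tilde F(r,Z_r)\,\d r\Big|\,\d P^n\\
\leq o(1)+P^n(|Z|_{[0,T]}>R)+C\|F^n-\tilde F\|_{L^1([0,T]\times\{|z|\leq R\})}.
\end{multline*}
Let $n\to\infty$, then $\tilde F\to F$ in $L^1_{\rm loc}$, and then $R\to\infty$. We find that limit points are carried by solutions. For the last claim, approximate $\Phi$ in $\mu$-probability by a continuous map $\Psi$, and pass to the limit in $\int1\wedge|Z-\Psi(Z_0)|_{[0,T]}\,\d P^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Each $A^M(X)$ is absolutely continuous. By Proposition \ref{prop:omega} and dominated convergence, $\sup_{|J|\leq\tau}\omega_\infty(X,J)$ tends to $0$ with $\tau$, $P$-almost everywhere. Fix a small $c>0$. For $\tau\leq\tau_0$, let $\Omega_\tau$ be the set of admissible solutions for which this supremum is at most $c$. As $\tau$ decreases to $0$, these sets increase to a set of full measure.

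For $Z,Z'\in\Omega_\tau$ and $|J|\leq\tau$, the bounds \eqref{Hbound}, with $N=\infty$, and \eqref{c1} give $[H]_J\leq Cc(D_J+[H]_J)$. If $c$ is small enough, then $[H]_J\leq D_J$, and so $|Z-Z'|_J\leq C|Z_s-Z'_s|$. Iterating,
\begin{equation}\label{lip}
|Z-Z'|_{[0,T]}\leq C^{1+T/\tau}|Z_0-Z_0'|\qquad\text{for }Z,Z'\in\Omega_\tau.
\end{equation}
In particular $Z\mapsto Z_0$ is injective on a set of full measure, and the conditional law of $Z$ given $Z_0$ is a Dirac mass. The ball was arbitrary, so every regular law is carried by a map.

The flows $\Phi^n$ of the mollified fields send the Lebesgue measure to measures with density at most $e^\Theta$. By Lemma \ref{lem:stab}, there is a regular law $P_*$ with standard Gaussian initial distribution. Let $\Phi$ be a map which carries it. If $P'$ is any regular law, then $(P_*+P')/2$ is regular, hence carried by a map. That map equals $\Phi$ almost everywhere, which proves (ii). The last part of Lemma \ref{lem:stab} gives (iv), and (i) follows by Fatou's lemma. Finally, (iii) is \eqref{lip} applied to $P_*$.
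\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The superposition principle \cite{AC} states the following. A weakly continuous curve of probability measures $\mu_t$ which solves the continuity equation, with $\iint|F|(1+|z|)^{-1}\d\mu_t\,\d t<\infty$, is the family of marginals of a law carried by solutions. So (a) follows from Theorem \ref{th:main}(ii).

For (b), let $Z^n$ be the strong solutions with mollified drift. Apply Theorem \ref{th:main}(iv) for each path of $B$. By dominated convergence, $(Z^n)$ is a Cauchy sequence in probability. Its limit $Z^\sigma$ is adapted and, conditionally on $B$, equals $\Phi^{\sigma B}(Z_0)$. Uniqueness is Theorem \ref{th:main}(ii) applied to the conditional law. The densities of $Z^\sigma_t$ are bounded by $e^\Theta\|f_0\|_\infty$, so Lemma \ref{lem:stab}, with $F^n=F$, gives the limit as $\sigma\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:classical}}
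Now $G$ is H\"older continuous with compact support. Hence \eqref{LP} holds with the H\"older exponent $\beta$, and
\begin{equation}\label{sup}
|G_M|+M^{-1}|D_xG_M|\leq CM^{-\beta}.
\end{equation}
In particular every solution is admissible. We choose $\varepsilon$ such that $\kappa':=\beta-\frac{d+1}{d+2}-2\varepsilon>0$, and we take for $P$ the restriction of $P_*$ to a ball of initial conditions.

Apply \eqref{self} to the translates $G_M(\cdot,\cdot+j/M)$, $j\in\mathbb Z^d$. The sum of the corresponding functions $\Xi$ over $|j|\leq R+\sqrt d$ has expectation at most $CR^dM^{\varepsilon-1-2\beta}$. Divide it by $R^dM^{3\varepsilon-1-2\beta}$ and sum over dyadic $1\leq R\leq M$ and over $M$. The result has finite expectation. With Proposition \ref{prop:omega}, this shows that
\begin{equation}\label{shifts}
\sum_{|j|\leq R+\sqrt d}[A^M(X+j/M)]_{[0,T]}^2\leq C(Z)R^dM^{4\varepsilon-1-2\beta}\qquad\text{for all }M\text{ and }1\leq R\leq M.
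\end{equation}

Fix a solution $Z$ satisfying \eqref{shifts}, and let $Z'$ be \emph{any} solution with the same initial point. Let $|J|\leq\tau_0$, $y=\|Y\|_J$ and $R=\max(1,My)$. By \eqref{sup},
\begin{equation}\label{h1}
[H^M]_J\leq C|J|\,y\,M^{1-\beta}R^{-1}.
\end{equation}
We claim that, if $R\leq M$,
\begin{equation}\label{h2}
[H^M]_J\leq C(Z)\,y\,R^{d/2}M^{1/2-\beta+2\varepsilon}.
\end{equation}
When $My\leq1$, this follows from Lemma \ref{lem:pert} and \eqref{shifts}. Otherwise, cut $J$ into at most $R^p+1\leq2R^2$ intervals $J_i$ with $[Y]_{J_i}\leq1/M$. For each $i$ there is $j_i\in\mathbb Z^d$ such that $|j_i|\leq R+\sqrt d$ and $M\|X'-X-j_i/M\|_{J_i}\leq2+\sqrt d$. By Lemma \ref{lem:pert} and the Cauchy--Schwarz inequality,
\[
[A^M(X')]_J\leq C\sum_i[A^M(X+j_i/M)]_{J_i}\leq CR\Big(\sum_{|j|\leq R+\sqrt d}[A^M(X+j/M)]_J^2\Big)^{1/2}.
\]
Since $[H^M]_J\leq[A^M(X)]_J+[A^M(X')]_J$ and $R=My$, the claim follows from \eqref{shifts}.

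Use \eqref{h2} when $R\leq M^{1/(d+2)}$ and \eqref{h1} otherwise. In both cases $[H^M]_J\leq C(Z)yM^{-\kappa'}$. Using \eqref{h1} once more,
\[
[H]_J\leq C(Z)\,\|Y\|_J\sum_M\min(M^{-\kappa'},|J|M).
\]
The sum tends to $0$ with $|J|$. By \eqref{c1}, two solutions $Z,Z'$ as above which agree at a time $s$ therefore agree on an interval whose length does not depend on $s$. Hence $Z'=Z$. This holds for $P_*$-almost every $Z$, and so for almost every initial point. \qed

\section{Counter example}\label{sec:ce}
We prove Theorem \ref{th:ce} with a random field made of alternating shears. Such fields go back to Pierrehumbert \cite{Pie}, and random fields were used to disprove pathwise uniqueness by Hess-Childs and Rowan \cite{HR}. Here the coefficients of a shear of frequency $2^k$ are renewed after each time $2^{-k}$, so that the shear acts on all bounded velocities at once.

We may assume that $1/4\leq\beta<1/2$. Let $k_0$ be a large integer. For $k\geq k_0$ set
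\[
n_k=\lceil2^k/k^2\rceil,\qquad\tau_k=n_k2^{-k},\qquad u_k=2^{-\theta k},\qquad\text{where }\theta=\tfrac12\big(\tfrac12-\beta\big)<\beta.
\]
Let $I_k=[\sum_{m>k}\tau_m,\sum_{m\geq k}\tau_m]$, so that $I_{k-1}$ comes just after $I_k$. For $k_0$ large these intervals lie in $[0,T\wedge1]$. Cut $I_k$ into $n_k$ \emph{cells} of length $2^{-k}$, with midpoints $t_{k,j}$. Let $e_k$ be the first or the second basis vector of $\R^d$, according to the parity of $k$. Let $\varphi\geq0$ be smooth, supported in $(-1/2,1/2)$, with integral $1$. For $t\in I_k$ define
\[
b(t,x)=2^{-\beta k}\sum_j\varphi\big(2^k(t-t_{k,j})\big)\big(\xi_{k,j}\cos(2^kx\cdot e_k)+\xi'_{k,j}\sin(2^kx\cdot e_k)\big)\,e_{k-1},
\]
and set $b=0$ at all other times. The coefficients $\xi_{k,j},\xi'_{k,j}$ are independent and uniform on $[-1,1]$ under a probability $\PP$. Every realization of $b$ is bounded, divergence free, $\beta$-H\"older continuous in $(t,x)$ and smooth for $t>0$.

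Let $b^n$ be obtained by setting $b$ to zero on $I_k$ for all $k>n$. Let $\Phi^n$ be the flow in $\R^{2d}$ of \eqref{wind} or of \eqref{newton} with the field $b^n$. It preserves the Lebesgue measure. Put $h_n=(0,\pi2^{-n}e_n)$.

\begin{lemma}\label{lem:ce}
If $k_0$ is large enough, there is $c_0>0$ such that, for all $n\geq k_0$ and all $z=(v,x)$ with $|v|\leq1/2$,
\[
\PP\big(|\Phi^n(z+h_n)-\Phi^n(z)|_{[0,T]}\geq c_0\big)\geq1/2.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:ce}]
By Lemma \ref{lem:ce}, Fubini's theorem and dominated convergence, there is a realization of $b$ for which $\Phi^n(\cdot+h_n)-\Phi^n$ does not tend to $0$ locally in measure. Since $h_n\to0$, the sequence $\Phi^n$ does not converge locally in measure.

By Lemma \ref{lem:stab}, there is a regular law $P$ for $b$ with Gaussian initial distribution. Suppose that it is unique. For any event $U$, put $\psi=\mathbf 1_U-P(U\,|\,Z_0)$. Then $(1+\psi)P$ is a regular law with the same initial distribution, so $\psi=0$. Thus $P$ is carried by a map. Lemma \ref{lem:stab} now implies that $\Phi^n$ converges locally in measure, a contradiction.
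\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ce}]
Let $X,X'$ be the positions of the two particles and $Y=X'-X$. Let $\mathcal F_k$ be generated by the coefficients attached to the intervals $I_m$, $m>k$. On $I_k$ the field is orthogonal to $e_k$. So $X\cdot e_k$ and $X'\cdot e_k$ are affine on $I_k$ and $\mathcal F_k$-measurable. For $k_0$ large, their slopes are at most $1$ in modulus and differ by at most $C\sum_{m>k}2^{-\beta m}\tau_m\leq2^{-\beta k}$.

Call the cell $(k,j)$ \emph{active} if $|\sin(2^{k-1}Y_{t_{k,j}}\cdot e_k)|\geq u_k$. Throughout an active cell, $\sin(2^{k-1}Y_t\cdot e_k)$ keeps its sign and has modulus at least $u_k/2$. Let $E_k\in\mathcal F_k$ be the event that at least half of the cells of $I_k$ are active. By the choice of $h_n$, the event $E_n$ is sure.

Let $k_0<k\leq n$ and $t^*\in I_{k-1}$. Put $m(t)=1$ for \eqref{wind} and $m(t)=t^*-t$ for \eqref{newton}. Up to an $\mathcal F_k$-measurable term, $Y_{t^*}\cdot e_{k-1}$ equals $\sum_j(\xi_{k,j}\operatorname{Re}c_j+\xi'_{k,j}\operatorname{Im}c_j)$, where
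\[
c_j=2^{-\beta k}\int m(t)\,\varphi\big(2^k(t-t_{k,j})\big)\,2i\sin(2^{k-1}Y_t\cdot e_k)\,e^{i2^{k-1}(X_t+X'_t)\cdot e_k}\,\d t
\]
is $\mathcal F_k$-measurable. On a cell, the phase of the exponential stays within $1/2$ of its value at the midpoint. On $E_k$, at least $n_k/4$ cells are active and satisfy $m\geq\tau_k/5$ throughout. For these cells, $|c_j|\geq c\,2^{-\beta k}\tau_ku_k2^{-k}$. Hence, on $E_k$, the conditional standard deviation of $2^{k-2}Y_{t^*}\cdot e_{k-1}$ given $\mathcal F_k$ is at least
\[
c\,n_k^{1/2}\,2^{-\beta k}\tau_ku_k\geq c\,k^{-3}2^{\theta k}\geq1.
\]

The conditional density $f$ of this variable is log-concave, being that of a sum of independent uniform variables. It is therefore unimodal and bounded by the inverse of its standard deviation \cite[Lemma 5.5]{LV}. So $\sum_{l\in\mathbb Z}f(y+\pi l)\leq2+1/\pi$ for all $y$. Consequently, on $E_k$, each cell of $I_{k-1}$ fails to be active with conditional probability at most $Cu_{k-1}$. Markov's inequality gives $\PP(E_k\setminus E_{k-1})\leq2Cu_{k-1}$. Thus
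\[
\PP(E_{k_0})\geq1-2C\sum_{k\geq k_0}u_k\geq1/2
\]
for $k_0$ large. On $E_{k_0}$ we have $|Y|_{[0,T]}\geq c_0:=2^{1-k_0}u_{k_0}$.
\end{proof}

\begin{remark}
For $d\geq3$ and $T\geq2$, the force in \eqref{newton} can be taken independent of time. It suffices to replace $t$ by the third coordinate $x^3$ in the definition of $b$. Consider particles with $x^3\in[-1,0]$ and $v^3\in[1,2]$ initially. As functions of $x^3$, their first two coordinates solve \eqref{newton} with the force $b/(v^3)^2$, and the proof above applies to them.
\end{remark}

\section{Smoothing properties of almost flat families}\label{sec:av}
This section contains the proof of Theorem \ref{th:av}. Constants depend only on $d,p,\delta,\Lambda$ and on a parameter $K\geq1$, which will take a bounded number of values. For bounded $N$ the theorem follows from the bound on $\|\bg(t)\|_\infty$. We thus suppose that $N$ is large in terms of these parameters.

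We dilate time and space by the factor $N$, and keep the names $\gamma$ and $g$. The curves are still $\Lambda$-Lipschitz. They are defined on an interval $I_0$ with $1\leq|I_0|\leq N$, and $g$ has frequency $1$. Assumption (A2) becomes
\begin{equation}\label{flat}
|\gamma-\gamma'|_J\leq N^\delta\quad\Longrightarrow\quad\|\gamma-\gamma'-\ell\|_J\leq1\ \text{ for some affine }\ell.
\end{equation}
From now on $I$ and $J$ denote subintervals of $I_0$. We write $a_J(\gamma)=[A^g(\gamma)]_J$ and $\mathcal E(J)=\|g\|^2_{L^2(J\times\R^d)}$. The dilation multiplies $a_{I_0}^2$ by $N^2$ and $\mathcal E(I_0)$ by $N^{d+1}$. So we have to prove that
\begin{equation}\label{goal}
\int_\Gamma a_{I_0}(\gamma)^2\,P(\d\gamma)\leq CN^{2/p-1+3d\delta-d}\,\mathcal E(I_0).
\end{equation}

Let $L$ be the largest power of $2$ such that $L^3\leq N^\delta$, and set
\[
\rho=L^2,\qquad\lambda=L^{2/p-1}(\log L)^2.
\]
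A set $\cT\subset\Gamma$ is \emph{separated on $J$} if $|\gamma-\gamma'|_J\geq\rho$ for any two distinct elements. By (A1), the labels of its elements are then at mutual distance at least $1/N$, so that
\begin{equation}\label{card}
\#\cT\leq CN^{2d}.
\end{equation}
On the space of affine functions $\ell(t)=y+ct$ we use the measure $\d\ell=\d y\,\d c$. In the coordinates $(\ell(t),c)$ it has density $1$, for any $t$. In the coordinates $(\ell(t),\ell(t'))$ it has density $|t-t'|^{-d}$.

\subsection{The frozen family}
We first freeze one curve $\gamma$ and consider its affine perturbations. For this family, the integrals over distant time intervals are almost orthogonal, whatever the shape of $\gamma$.

\begin{lemma}\label{lem:frozen}
Let $|I|\geq L$, and cut $I$ into $L$ equal intervals $J$. For every continuous curve $\gamma$,
\[
\int_{|\ell|_I\leq K\rho}a_I(\gamma+\ell)^2\,\d\ell\leq C\lambda\sum_J\int_{|\ell|_I\leq2K\rho}a_J(\gamma+\ell)^2\,\d\ell+CN^{-2d}\mathcal E(I).
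\]
\end{lemma}
\begin{proof}
Write $L=2^q$. For $0\leq i\leq q$, let $\mathcal D_i$ be the partition of $I$ into $2^i$ equal intervals. Let $A_U(\ell)$ be the increment of $A^g(\gamma+\ell)$ over an interval $U$. We use the Rademacher--Menshov decomposition: any subinterval of $I$ is a union of at most two elements of each $\mathcal D_i$ and of at most two pieces each contained in some $J$, all with disjoint interiors. By Minkowski's inequality,
\[
a_I(\gamma+\ell)\leq2\Big(\sum_Ja_J(\gamma+\ell)^p\Big)^{1/p}+2\sum_{i=0}^q\Big(\sum_{U\in\mathcal D_i}|A_U(\ell)|^p\Big)^{1/p}.
\]
Each inner sum has at most $L$ terms, so H\"older's inequality gives
\begin{equation}\label{RM}
a_I(\gamma+\ell)^2\leq CL^{2/p-1}\log L\,\Big(\sum_Ja_J(\gamma+\ell)^2+\sum_{i=0}^q\sum_{U\in\mathcal D_i}|A_U(\ell)|^2\Big).
\end{equation}

Let $\phi:\R^d\to[0,1]$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. With $I=[t_0,t_1]$, put $\psi(\ell)=\phi\big(\ell(t_0)/(K\rho)\big)\,\phi\big(\ell(t_1)/(K\rho)\big)$. This function equals $1$ when $|\ell|_I\leq K\rho$ and vanishes when $|\ell|_I>2K\rho$.

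Take $t,t'\in I$ with $|t-t'|\geq|I|/L\geq1$, and use the coordinates $y=\ell(t)$, $y'=\ell(t')$. The values $\ell(t_0)$ and $\ell(t_1)$ are linear in $(y,y')$, with coefficients bounded by $L$. So the derivatives of $\psi$ of order $2n$ are $O((L/\rho)^{2n})=O(L^{-2n})$, and they are supported in $\{|y|,|y'|\leq2K\rho\}$. Since $g$ has frequency $1$, we can write $\bg=\Delta_x^n\bg_n$ with $\|\bg_n(t')\|_{L^2}\leq C_n\|g(t')\|_{L^2}$. Integrating by parts in $y'$ and using the Cauchy--Schwarz inequality, we get
\[
\Big|\int\big\langle\bg(t,\gamma_t+\ell(t)),\bg(t',\gamma_{t'}+\ell(t'))\big\rangle\,\psi(\ell)\,\d\ell\Big|\leq C_nL^{-2n}\rho^d\,\|g(t)\|_{L^2}\|g(t')\|_{L^2}.
\]

Now expand $|A_U|^2=\sum_{J,J'\subset U}\langle A_J,A_{J'}\rangle$. The pairs of equal or adjacent intervals contribute at most $3\sum_{J\subset U}|A_J|^2$. The last display applies to all other pairs. Hence, for each $i$,
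\[
\sum_{U\in\mathcal D_i}\int|A_U|^2\psi\,\d\ell\leq3\sum_J\int a_J(\gamma+\ell)^2\psi\,\d\ell+C_nL^{-2n}\rho^dN\,\mathcal E(I).
\]
We integrate \eqref{RM} against $\psi$. As $L\geq N^{\delta/3}/2$, the lemma follows by taking $n$ large in terms of $d$ and $\delta$.
\end{proof}

\subsection{Estimation of the averages}
In order to sum Lemma \ref{lem:frozen} over the curves, we need two consequences of \eqref{flat}.

\begin{lemma}\label{lem:geom}
\begin{enumerate}[(i)]
\item If $\cT$ is separated on $J$ and $\gamma\in\Gamma$, at most $C$ curves $\gamma'\in\cT$ satisfy $|\gamma'-\gamma|_J\leq K\rho$.
\item Let $J\subset I$ with $|I|=L|J|$, and let $\gamma,\gamma'\in\Gamma$. Suppose that $|\gamma-\gamma'-\ell|_J\leq2$ for an affine function $\ell$ with $|\ell|_I\leq K\rho$. Then $|\gamma-\gamma'|_I\leq2K\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $N$ large we have $2K\rho<N^\delta$. In (i), \eqref{flat} attaches to each $\gamma'$ an affine function within distance $1$ of $\gamma'-\gamma$ on $J$. These functions are $(\rho-2)$-separated and lie in a ball of radius $K\rho+1$ of a normed space of dimension $2d$. Their number is bounded by a comparison of volumes.

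For (ii), let $J'$ be any interval such that $J\subset J'\subset I$ and $|\gamma-\gamma'|_{J'}\leq N^\delta$. The interval $J$ is one of them. By \eqref{flat}, there is an affine function $\ell'$ with $|\gamma-\gamma'-\ell'|_{J'}\leq1$. Then $|\ell-\ell'|_J\leq3$, hence $|\ell-\ell'|_I\leq6L$, and
\[
|\gamma-\gamma'|_{J'}\leq K\rho+6L+1\leq2K\rho<N^\delta.
\]
By continuity, the largest such interval $J'$ is $I$.
\end{proof}

The induction bears on the quantity
\[
S(I,K)=\sup_{\cT\text{ separated on }I}\ \sum_{\gamma\in\cT}\int_{|\ell|_I\leq K\rho}a_I(\gamma+\ell)^2\,\d\ell.
\]

\begin{proposition}\label{prop:ind}
If $1\leq|I|\leq L$, then $S(I,K)\leq C\rho^d\mathcal E(I)$. If $|I|>L$ and $I$ is cut into $L$ equal intervals $J$, then
\begin{equation}\label{rec}
S(I,K)\leq C\lambda\sum_JS(J,2K+2)+C\mathcal E(I).
\end{equation}
\end{proposition}
\begin{proof}
Let $\cT$ be separated on $I$, and suppose first that $1\leq|I|\leq L$. We have $a_I(\gamma+\ell)^2\leq|I|\int_I|\bg(t,\gamma_t+\ell(t))|^2\d t$. When $|\ell|_I\leq K\rho$, the slope of $\ell$ is at most $2K\rho/|I|$. Hence
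\[
\int_{|\ell|_I\leq K\rho}a_I(\gamma+\ell)^2\,\d\ell\leq C\rho^d\int_I\int_{|y-\gamma_t|\leq K\rho}|\bg(t,y)|^2\,\d y\,\d t.
\]
For fixed $(t,y)$, the curves with $|y-\gamma_t|\leq K\rho$ stay within $2K\rho+2\Lambda L\leq3K\rho$ of each other on $I$. By Lemma \ref{lem:geom}(i), a bounded number of them belong to $\cT$. Summing over $\cT$ gives the first claim.

Suppose now that $|I|>L$. By Lemma \ref{lem:frozen} and \eqref{card}, it is enough to show that, for each $J$,
\begin{equation}\label{regroup}
\sum_{\gamma\in\cT}\int_{|\ell|_I\leq2K\rho}a_J(\gamma+\ell)^2\,\d\ell\leq CS(J,2K+2).
\end{equation}
Let $\cT_J$ be a maximal subset of $\cT$ separated on $J$. For each $\gamma\in\cT$, choose $\bar\gamma\in\cT_J$ with $|\gamma-\bar\gamma|_J<\rho$. By \eqref{flat} there is an affine function $\ell_\gamma$ with $\|\gamma-\bar\gamma-\ell_\gamma\|_J\leq1$. Lemma \ref{lem:pert} gives $a_J(\gamma+\ell)\leq Ca_J(\bar\gamma+\ell_\gamma+\ell)$ for every $\ell$. So the left side of \eqref{regroup} is at most
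\[
C\sum_{\gamma\in\cT}\int_{\mathcal B_\gamma}a_J(\bar\gamma+\ell)^2\,\d\ell,\qquad\text{where }\mathcal B_\gamma=\{\ell:|\ell-\ell_\gamma|_I\leq2K\rho\}.
\]
As $|\ell_\gamma|_J\leq\rho+1$, the set $\mathcal B_\gamma$ is contained in $\{|\ell|_J\leq(2K+2)\rho\}$.

It remains to see that the sets $\mathcal B_\gamma$ attached to the same $\bar\gamma$ have bounded overlap. If two of them, $\mathcal B_\gamma$ and $\mathcal B_{\gamma'}$, intersect, then
\[
|\ell_\gamma-\ell_{\gamma'}|_I\leq4K\rho\qquad\text{and}\qquad|\gamma-\gamma'-(\ell_\gamma-\ell_{\gamma'})|_J\leq2.
\]
Lemma \ref{lem:geom}(ii) gives $|\gamma-\gamma'|_I\leq8K\rho$. Since $\cT$ is separated on $I$, Lemma \ref{lem:geom}(i) leaves a bounded number of choices for $\gamma'$ once $\gamma$ is given. This proves \eqref{regroup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:av}]
Start from $S(I_0,2)$ and apply \eqref{rec} until the intervals have length in $[1,L]$. The number $m$ of steps satisfies $L^m\leq N$. So $m$ is bounded in terms of $\delta$, and so are the successive values of $K$. As $\mathcal E$ is additive over partitions, Proposition \ref{prop:ind} yields
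\begin{equation}\label{Sfinal}
S(I_0,2)\leq C\lambda^m\rho^d\,\mathcal E(I_0)\leq CN^{2/p-1}(\log N)^{2m}\rho^d\,\mathcal E(I_0).
\end{equation}

Let $\cT$ be a maximal subset of $\Gamma$ separated on $I_0$. The sets $\Gamma(\gamma)=\{\gamma'\in\Gamma:|\gamma'-\gamma|_{I_0}<\rho\}$, $\gamma\in\cT$, cover $\Gamma$. By (A1), the elements of $\Gamma(\gamma)$ satisfy $|x_{\gamma'}-x_\gamma|\leq C\rho/N$ and $|v_{\gamma'}-v_\gamma|\leq C\rho/|I_0|$. Therefore
\[
P(\Gamma(\gamma))\leq C\rho^{2d}N^{-d}|I_0|^{-d}.
\]
For $\gamma'\in\Gamma(\gamma)$, \eqref{flat} provides an affine function $\ell'$ with $\|\gamma'-\gamma-\ell'\|_{I_0}\leq1$. The affine functions $\ell$ such that $|\ell-\ell'|_{I_0}\leq1$ form a set of measure $c|I_0|^{-d}$. Each of them satisfies $|\ell|_{I_0}\leq2\rho$ and $\|\gamma'-\gamma-\ell\|_{I_0}\leq4$. Averaging the bound of Lemma \ref{lem:pert} over this set, we find
\[
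a_{I_0}(\gamma')^2\leq C|I_0|^d\int_{|\ell|_{I_0}\leq2\rho}a_{I_0}(\gamma+\ell)^2\,\d\ell.
\]
It follows that $\int_\Gamma a_{I_0}^2\,\d P\leq C\rho^{2d}N^{-d}S(I_0,2)$. Since $\rho^{3d}\leq N^{2d\delta}$ and $(\log N)^{2m}\leq CN^{d\delta}$, the bound \eqref{Sfinal} gives \eqref{goal}.
\end{proof}

\end{document}
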